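\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dotp}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Sparse Support Recovery with Adversarial Outliers:\\ Sharp Thresholds beyond the $\ell_1$ Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a $k$-sparse vector of $\RR^n$, and of its support, from $m$ Gaussian measurements of which a fraction $\eta$ is chosen and replaced by an adversary. With $m\asymp k\log(en/k)$, the $\ell_1$ loss is known to succeed up to $\eta_1\approx0.239$, while exhaustive search succeeds up to $1/2$. We determine the cost of going beyond $\eta_1$ efficiently. It is governed by thresholds $\eta_1<\eta_2\le\eta_3\le\cdots$ defined by a scalar moment problem. For $j\ge2$ and $\eta<\eta_j$, we give a deterministic polynomial-time decoder that uses $\min(k^j,n^{j/2})$ measurements, up to logarithms. It handles all signals and corruptions simultaneously, is stable to dense noise, and returns a short list when $\eta\ge1/2$. For $\eta>\eta_{j-1}$, we prove that neither statistical query algorithms nor low-degree polynomial tests can lower this exponent. In these two models, the $\ell_1$ loss therefore has the best possible breakdown point until $m$ approaches $\min(k^2,n)$. Without sparsity, the best breakdown point with $O(n)$ measurements is $\eta_2\in(0.311,0.318)$. Finally, we show that $1-\eta_j\sim\sqrt{\pi/j}$.
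\end{abstract}

\section{Introduction}

\subsection{Sparse Regularization under Impulse Noise}

We consider observations
\[
y=\Phi x_0+w,
\]
where $x_0\in\RR^n$ has at most $k$ non-zero entries, $1\le k\le n$, and $\Phi\in\RR^{m\times n}$ has i.i.d.\ standard Gaussian entries. Degraux, Peyr\'e, Fadili and Jacques~\cite{DPFJ} analyzed, for a general design, the support of the solutions of
\begin{equation}\label{eq-primal}\tag{$\mathcal P_\alpha^\tau(y)$}
\min_{x\in\RR^n}\{\norm{x}_1 : \norm{\Phi x-y}_\alpha\le\tau\}
\end{equation}
for the non-smooth losses $\alpha\in\{1,\infty\}$. Their theorem requires $\norm{w}_\alpha$ to be small compared with the non-zero entries of $x_0$. They leave open the regime of large noise and the role of the noise model. Both matter for $\alpha=1$, since this loss is used against outliers, which may be arbitrarily large.

We say that the noise is \emph{$(\eta,\delta)$-admissible} if
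\[
\#\{i : |w_i|>\delta\}\le\eta m .
\]
The positions and values of the outliers are arbitrary and may depend on $\Phi$ and $x_0$. By Markov's inequality, this model contains every sum of an $\eta'm$-sparse vector, $\eta'<\eta$, and a dense noise of $\ell_\alpha$-norm at most $(\eta-\eta')\delta m^{1/\alpha}$, for any $\alpha\in[1,\infty]$.

For $\delta=0$ and $m$ of order $k\log(en/k)$, problem~\eqref{eq-primal} with $\alpha=1$ and $\tau=\norm{w}_1$ recovers $x_0$ whenever $\eta<0.239$. The $\ell_1$ loss breaks down just above this value~\cite{DMT,KP}. Yet the same number of measurements determines $x_0$ for every $\eta<1/2$. This paper addresses the resulting question: is $0.239$ a limit of the $\ell_1$ loss only, and how many measurements does an efficient decoder need beyond it?

\subsection{Notations}

The support of $x_0$ is $I$, and $\underline x=\min_{i\in I}|x_{0,i}|$. The rows of $\Phi$ are $a_1,\dots,a_m$, and $a$ denotes a standard Gaussian vector. We assume $n\ge2$ and set
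\[
N=\min(k^2,n).
\]
For matrices and tensors, $\norm{\cdot}_p$ is the entrywise norm. The operator and nuclear norms are $\norm{\cdot}_\op$ and $\norm{\cdot}_*$, and $A^*$ is the transpose of $A$.

The variable $Z$ is standard Gaussian, with density $\varphi$, and $h_l=\mathrm{He}_l/\sqrt{l!}$ are its orthonormal Hermite polynomials. The Hermite tensor $H_l(a)$ has entries $(l!)^{-1/2}\prod_{t\le n}\mathrm{He}_{d_t}(a(t))$, where $a(t)$ is the $t$-th coordinate of $a$ and $d_t$ is the multiplicity of $t$ among the $l$ indices. Hermite tensors of different orders are orthogonal. For a unit vector $v$ and a tensor $U$ of order $l$,
\begin{equation}\label{eq-hermite}
\dotp{H_l(a)}{v^{\otimes l}}=h_l(\dotp av)
\qquad\text{and}\qquad
\EE\dotp{H_l(a)}{U}^2\le\norm{U}_2^2,
\end{equation}
with equality if $U$ is symmetric.

\subsection{Blind Pairs and Dual Certificates}

Think of $Z$ as a clean measurement and of $Y$ as its corrupted version. We call a pair of real random variables $(Z,Y)$ \emph{$j$-blind} if $Z$ is standard Gaussian and $\EE[h_l(Z)\mid Y]=0$ for $1\le l\le j$. Observing $Y$ then does not change the first $j$ moments of $Z$. Our thresholds are
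\begin{equation}\label{eq-eta}
\eta_j=\inf\{\PP(Y\ne Z) : (Z,Y)\text{ is $j$-blind}\}.
\end{equation}
They form a non-decreasing sequence.

Lower bounds on $\eta_j$ come from \emph{dual certificates}, by which we mean finite sets $\mathcal D$ of polynomials $p$ of degree at most $j$ with $\EE p(Z)=0$. Let $p_y\in\mathcal D$ minimize $p(y)$, and let
\[
u_{\mathcal D}(z)=\max\Big\{\max_{p\in\mathcal D}p(z),\ 1+\min_{p\in\mathcal D}p(z)\Big\}.
\]
Then $\mathbf 1_{z=y}+p_y(z)\le u_{\mathcal D}(z)$ for all $y,z$. Since $\EE p_Y(Z)=0$ for a $j$-blind pair,
\begin{equation}\label{eq-dual}
1-\eta_j\le\EE u_{\mathcal D}(Z).
\end{equation}
The following values are established in Section~\ref{sec-values}.

\begin{prop}[Thresholds]\label{prop-values}
We have $\eta_1=\PP(|Z|>\sqrt{2\log2})=0.2390\ldots$, $\ 0.311<\eta_2<0.318$ and $\eta_{12}>1/2$. Moreover, $1-\eta_j\sim\sqrt{\pi/j}$ as $j\to\infty$.
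\end{prop}

Thus $\eta_1$ is exactly the breakdown point of the $\ell_1$ loss found in~\cite{DMT,KP}.

\subsection{Moment detection and restricted regularity conditions}

Definition~\eqref{eq-eta} only involves adversaries that treat each measurement separately. The next two lemmas, proved in Section~\ref{sec-proof}, handle arbitrary ones. The first says that below $\eta_j$, sorting the corrupted measurements always reveals a non-Gaussian moment of order at most $j$.

\begin{lem}[Moment detection]\label{lem-detect}
Let $\eta<\eta_j$. There is an integer $q\ge1$, depending only on $(j,\eta)$, with the following property. Let $z,r\in\RR^m$, with $r_1\le\dots\le r_m$, satisfy
\begin{itemize}
\item[(a)] $|\frac1m\#\{i:z_i\in A\}-\PP(Z\in A)|\le1/q$ for every interval $A$;
\item[(b)] $\frac1m\sum_i|h_j(z_i)|\le\EE|h_j(Z)|+1/q$;
\item[(c)] $\#\{i:|r_i-z_i|>1/q\}\le\eta m$.
\end{itemize}
Then $|\frac1m\sum_{i\le pm/q}h_l(z_i)|\ge1/q$ for some integers $1\le l\le j$ and $1\le p\le q$.
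\end{lem}

The second lemma controls these moments on tractable convex sets. With exponents $b_j$ depending only on $j$, fixed in its proof, let
\[
m_1=k\log(en/k),\qquad m_2=\min\{n,\ k^2\log^{b_2}(en)\},\qquad m_j=N^{j/2}\log^{b_j}(en)\quad(j\ge3).
\]

\begin{lem}[Restricted regularity]\label{lem-reg}
Let $j,K\ge1$ be integers, $\eps>0$ and $s=\min(Kk,n)$. For $1\le l\le j$ there is a compact convex set $\Kk_l=-\Kk_l$ of tensors of order $l$, with an explicit semidefinite description of size $n^{O(j)}$, such that
\[
\{v^{\otimes l}: v\text{ is $s$-sparse},\ \norm v_2=1\}\subset\Kk_l\subset\{U:\norm U_2\le1\}.
\]
If $m\ge C(j,K,\eps)\,m_j$, then with probability at least $1-1/n$,
\begin{align}
\Big|\frac1m\#\{i:\dotp{a_i}v\in A\}-\PP(Z\in A)\Big|&\le\eps,\tag{R1}\label{R1}\\
\frac1m\sum_{i=1}^m|\dotp{H_l(a_i)}U|&\le\EE|\dotp{H_l(a)}U|+\eps,\tag{R2}\label{R2}
\end{align}
for all $s$-sparse unit vectors $v$, all intervals $A$, all $l\le j$ and all $U\in\Kk_l$.
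\end{lem}

Because of the absolute values, \eqref{R2} bounds the moment tensor of \emph{every} subset of the rows. This is what allows the subset to depend on the adversary.

\subsection{Main result}

Our lower bounds concern the following instance. Fix a pair $(Z,Y)$ with $\PP(Y\ne Z)<\eta$. For a unit vector $v$, let $P_v$ be the law of $(a,y)\in\RR^n\times\RR$, where $y$ is drawn from the conditional law of $Y$ given $Z=\dotp av$. Let $P_0$ be the product of the marginals of $P_v$. Draw $x_0$ from the law $\Pi$ of a uniform unit vector on a uniformly chosen support of size $k$. Then $m$ independent samples from $P_{x_0}$ form an instance $(\Phi,y)$ whose noise is $(\eta,0)$-admissible with probability $1-e^{-\Omega(m)}$. We write $\EE_1$ for the expectation over this instance, and $\EE_0,\Var_0$ for samples from $P_0$.

A \emph{statistical query algorithm with sample size $m$}~\cite{FGRVX} adaptively chooses measurable functions $f:\RR^n\times\RR\to[0,1]$. For each, an oracle returns a number within $\max\{1/m,\sqrt{p(1-p)/m}\}$ of $p=\int f\,dP_{x_0}$.

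\begin{thm}\label{thm-main}
Let $j\ge1$ and $\eta\in(0,1)$.

\smallskip\noindent
\textnormal{(i)} Suppose that $\eta<\eta_j$. There are a constant $C=C(j,\eta)$ and a deterministic decoder, with input $(\Phi,y,k,\delta)$ and running time polynomial in $m$, $n$ and $\log(2+\norm y_\infty/\delta)$, with the following property. If $m\ge Cm_j$, then with probability at least $1-1/n$ over $\Phi$, for all $k$-sparse $x_0$, all $\delta>0$ and all $(\eta,\delta)$-admissible $w$, the decoder returns at most $4/(1-\eta)$ vectors, one of which satisfies
\[
\norm{\hat x-x_0}_2\le C\delta .
\]
If $\eta<1/2$, it returns only this vector. If $\underline x>2C\delta$, then $\{i:|\hat x_i|>C\delta\}=I$ and $\sign(\hat x_I)=\sign(x_{0,I})$.

\smallskip\noindent
\textnormal{(ii)} Suppose that $j\ge2$ and $\eta>\eta_{j-1}$, and build the above instance from a $(j-1)$-blind pair. Let $D\ge1$ be an integer and
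\begin{equation}\label{eq-hard}
1\le m\le\frac1{60}\Big(\frac{\sqrt N}{2jD}\Big)^j .
\end{equation}
There is an oracle for which every statistical query algorithm with sample size $m$, making $Q$ queries and returning $M$ vectors, has probability at most $(2Q+M)e^{-D}$ of returning one within distance $1/2$ of $x_0$. Moreover, if $f(\Phi,y)$ is a polynomial of degree at most $D$ in $\Phi$, with arbitrary measurable coefficients in $y$ and $\EE_0f^2<\infty$, then
\[
|\EE_1f-\EE_0f|\le\tfrac1{20}\sqrt{\Var_0f}.
\]
\end{thm}

\begin{table}[t]
\centering
\caption{Measurements needed for efficient recovery. The first row is known. The others hold up to a factor $n^{o(1)}$, with necessity in the sense of Theorem~\ref{thm-main}(ii).}
\label{tab}
\smallskip
\begin{tabular}{lll}
\toprule
Fraction of outliers & Right endpoint & Measurements\\
\midrule
$0<\eta<\eta_1$ & $0.2390\ldots$ & $k\log(en/k)$\\
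$\eta_1<\eta<\eta_2$ & between $0.311$ and $0.318$ & $\min(k^2,n)$\\
$\eta_{j-1}<\eta<\eta_j$ & $1-(1+o(1))\sqrt{\pi/j}$ & $\min(k^j,n^{j/2})$\\
\bottomrule
\end{tabular}
\end{table}

When $m\le N^{j/2-\eps}$, part~(ii) applies with $D$ of order $N^{\eps/j}$. The two parts therefore match at every $\eta>\eta_1$ that is not itself a threshold, as summarized in Table~\ref{tab}. We single out three consequences, where optimality refers to the two models of part~(ii).
\begin{itemize}
\item For $k=n^\beta$ with $0<\beta<1$, and $Ck\log n\le m\le N^{1-\eps}$, the $\ell_1$ loss has the optimal breakdown point. An arbitrarily small improvement costs a polynomial factor in $m$.
\item For $k=n$, Gaussian codes of small constant rate can be decoded in polynomial time from $31\%$ of adversarial errors. The optimal fraction is $\eta_2$, and it does not improve for $m\le n^{3/2-\eps}$.
\item As $\eta\to1$, the optimal exponent of $N$ for list recovery is $(\frac\pi2+o(1))(1-\eta)^{-2}$.
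\end{itemize}

The result has three limitations. First, part~(ii) is unconditional within its two models, but it is not a lower bound for all polynomial-time algorithms. Lattice reduction beats these models on some noiseless discrete problems~\cite{ZSWB}. Our hard instance may, however, contain a constant fraction of pure-noise observations, since mixing with an independent pair preserves blindness. Second, the constant $C$ comes from a compactness argument and is not explicit. Third, the thresholds are specific to Gaussian designs, and we do not prove that all of them are distinct.

\subsection{Relation to Prior Works}

Decoding with the $\ell_1$ loss was analyzed by Cand\`es and Tao~\cite{CT}. The constant $0.239$ is due to Dwork, McSherry and Talwar~\cite{DMT}. Karmalkar and Price~\cite{KP} reached it for sparse vectors with dense noise, so the case $j=1$ of Theorem~\ref{thm-main}(i) is essentially theirs. To our knowledge, no larger fraction has been published for a polynomial-time decoder with $O(k\log(en/k))$ Gaussian measurements, even when $k=n$. The non-convex $\ell_p$ losses approach $1/2$ as $p\to0$~\cite{WXT}, but that analysis concerns global minimizers.

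List-decodable regression~\cite{KKK,RY} uses $n^{\mathrm{poly}(1/(1-\eta))}$ samples, and statistical query lower bounds with a different exponent appear in~\cite{DKPPS}. That model differs from ours: the adversary also supplies rows of $\Phi$, but does not select the inliers. Evidence for a gap between $k$ and $k^2$ is known when rows are corrupted~\cite{BB}, and for the symmetric mixture $y_i=\pm\dotp{a_i}{x_0}$~\cite{AV}, which corresponds to $\eta=1/2$. Variable selection under adaptively chosen noise, with a different error criterion, is studied in~\cite{CLTZ}.

Part~(ii) follows the moment-matching method of~\cite{DKS} and the low-degree method~\cite{KWB}. In the terminology of~\cite{DPLB}, a $j$-blind pair has generative exponent larger than $j$. That paper shows that a fixed single-index model of exponent $j\ge2$ has computational sample complexity of order $n^{j/2}$; see~\cite{CWLYW} for sparse vectors. These algorithms assume i.i.d.\ labels depending on a single direction. Our contribution is to show that the scalar problem~\eqref{eq-eta} governs every adversary, with no loss in the exponent or in the fraction of outliers, and to evaluate its thresholds.

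The decoder borrows three ideas. Projecting a moment estimate on a convex set is used in~\cite{PVY}. Extracting a few directions from a Hermite tensor of bounded norm is used in~\cite{DKKTZ}. Our relaxation for odd orders adapts the Cauchy--Schwarz argument of~\cite{BM,HSS}. The construction for large $j$ in Section~\ref{sec-values} starts from the modular reduction behind continuous LWE~\cite{BRST}.

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

We first prove the two lemmas. One case of Lemma~\ref{lem-reg} is deferred to Appendix~\ref{app}.

\paragraph{Proof of Lemma~\ref{lem-detect}}
Suppose that there is a counterexample $(m,z,r)$ for every $q$, and let $(Z_q,Y_q)=(z_i,r_i)$ with $i$ uniform. By~(a), $Z_q$ converges in law to $Z$. By~(b) and Fatou's lemma, $\EE|h_j(Z_q)|\to\EE|h_j(Z)|$, so the variables $|h_j(Z_q)|$ are uniformly integrable. The same holds for $h_l(Z_q)$, $l\le j$, because $|h_l|\le C_j(1+|h_j|)$.

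Condition~(a), applied to a point, gives $m\ge q$. Each event $\{Y_q\le t\}$ is an initial segment of indices. It therefore differs from some $\{i\le pm/q\}$, $0\le p\le q$, by an event of probability at most $2/q$. Since the conclusion of the lemma fails, uniform integrability yields
\[
\sup_{t}\big|\EE[h_l(Z_q)\mathbf 1_{Y_q\le t}]\big|\to0\qquad(1\le l\le j).
\]
Along a subsequence, $(Z_q,Y_q)$ converges in law in $\RR\times[-\infty,\infty]$ to a pair $(Z,Y)$. Then $\EE[h_l(Z)\mathbf 1_{Y\le t}]=0$ for all but countably many $t$. As $\EE h_l(Z)=0$ too, we get $\EE[h_l(Z)\mid Y]=0$. By~(c) and the portmanteau theorem, $\PP(|Y-Z|>\eps)\le\eta$ for every $\eps>0$. Replacing infinite values of $Y$ by $0$ gives a $j$-blind pair with $\PP(Y\ne Z)\le\eta<\eta_j$, a contradiction. \qed

\paragraph{Proof of Lemma~\ref{lem-reg}}
The sets $\{a:\dotp av\in A\}$, with $v$ $s$-sparse and $A$ an interval, have VC dimension $O(s\log(en/s))=O(Km_1)$. By the VC inequality and bounded differences~\cite{Ver}, \eqref{R1} fails with probability at most $e^{-c\eps^2m}\le1/(2n)$.

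For~\eqref{R2}, fix $l$, take independent random signs $\xi_i$, and set
\[
G=\frac1m\sum_{i=1}^m\xi_iH_l(a_i),\qquad R=\sup_{U\in\Kk_l}\dotp GU,\qquad\nu=2\lceil\log(2jn)\rceil .
\]
Symmetrization and contraction~\cite[Lemma~6.3 and Theorem~4.12]{LT} give
\[
\Big\|\sup_{U\in\Kk_l}\Big|\frac1m\sum_i|\dotp{H_l(a_i)}U|-\EE|\dotp{H_l(a)}U|\Big|\,\Big\|_{L^\nu}\le4\norm R_{L^\nu}.
\]
It suffices to prove $\norm R_{L^\nu}\le\eps/(4e)$. Indeed, Markov's inequality then bounds the failure probability for this $l$ by $e^{-\nu}\le1/(2jn)$.

We write $A\lessapprox B$ if $A\le C\log^C(emn)B$ with $C=C(j)$, and use two standard tools. The first is hypercontractivity: the $L^\nu$ norm of any seminorm of $G$, or of $H_l(a)$, is at most $\nu^{(l+1)/2}$ times its $L^2$ norm, for every $\nu\ge2$. Consequently, a maximum of polynomially many such variables costs only logarithmic factors. The second is~\cite[Theorem~I]{Tropp}: independent centered $d_1\times d_2$ matrices $S_i$ satisfy
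\begin{equation}\label{eq-matrix}
\EE\Big\|\sum_iS_i\Big\|_\op^2\le C\log^2(d_1+d_2)\Big(\Big\|\sum_i\EE S_iS_i^*\Big\|_\op+\Big\|\sum_i\EE S_i^*S_i\Big\|_\op+\EE\max_i\norm{S_i}_\op^2\Big).
\end{equation}
Let $H$ be $H_l(a)$ reshaped as an $n^p\times n^{l-p}$ matrix. Applying~\eqref{eq-hermite} to each coordinate of $H^*x$ or $Hx$ gives
\begin{equation}\label{eq-var}
\norm{\EE HH^*}_\op\le n^{l-p},\qquad\norm{\EE H^*H}_\op\le n^p,\qquad\EE\norm H_2^2\le n^l.
\end{equation}
Hence, for $p\le l/2$ and $m\ge n^p$, the same reshaping of $G$, or of any partial sum of $G$, satisfies
\begin{equation}\label{eq-flat}
\EE\norm G_\op^2\lessapprox n^{l-p}/m+n^l/m^2\lessapprox n^{l-p}/m .
\end{equation}

\emph{Sparse relaxation.} Take $\Kk_l=\{U:\norm U_2\le1,\ \norm U_1\le s^{l/2}\}$. For $l=1$, the vector $\sqrt m\,G$ is standard Gaussian. The Gaussian width of $\Kk_1$ and Gaussian concentration~\cite{Ver} give $\norm R_{L^\nu}^2\le C(s\log(en/s)+\nu)/m$. For $l\ge2$, the entries of $G$ have variance at most $1/m$, and $R\le s^{l/2}\norm G_\infty$. Thus $\norm R_{L^\nu}^2\lessapprox s^l/m$.

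\emph{Spectral relaxation.} For $l=2p$, take the unit ball of the nuclear norm of the $n^p\times n^p$ reshaping. Then $R=\norm G_\op$, and~\eqref{eq-flat} gives
\begin{equation}\label{eq-dense}
\norm R_{L^\nu}^2\lessapprox n^{l/2}/m\qquad\text{for }m\ge n^{l/2}.
\end{equation}
Appendix~\ref{app} constructs a set satisfying~\eqref{eq-dense} for odd $l\ge3$. For $l=2$ no logarithm is needed. Indeed, $\sqrt2\,G=\frac1m\sum_i\xi_i(a_ia_i^*-\mathrm{Id})$, and Bernstein's inequality on a $1/4$-net of the sphere gives $\norm R_{L^\nu}\le C(\sqrt{(n+\nu)/m}+(n+\nu)/m)$.

We use the spectral relaxation for $l\ge2$ when either $j=2$ and $m_2=n$, or $j\ge3$ and $k^2>n$. Otherwise we use the sparse one. In each case $\norm R_{L^\nu}\le\eps/(4e)$ once $b_j$ and then $C(j,K,\eps)$ are large enough. \qed

\paragraph{Proof of Theorem~\ref{thm-main}(i)}
We begin by fixing constants, all depending only on $(j,\eta)$. Take $q$ from Lemma~\ref{lem-detect}, and set
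\[
\zeta=1-\eta,\qquad\gamma=\frac1{2q^2},\qquad\lambda=\sqrt{1-\gamma^2/16}.
\]
Choose $B$ with $\PP(|Z|>B)\le\zeta/4$, and an integer $L$ such that $\theta=\lambda^L\le\zeta^2/(256(2B+1))$. Let $s_t=2k(1+64q^4)^t$ and $K=s_L/k$. Choose $\eps\le\min\{1/(4q),\zeta^2/32\}$, with also $\eps\le(1/2-\eta)/2$ if $\eta<1/2$. We work on the event of Lemma~\ref{lem-reg}, so the rest of the proof is deterministic.

\emph{Step 1: reducing the error by a constant factor.}
Given a vector $x$, a radius $\rho$ and a depth $t<L$, we define the \emph{children} of $x$. Order the rows so that the residual $y-\Phi x$ is non-decreasing. For $1\le l\le j$ and $1\le p\le q$, compute
\[
T=\frac1m\sum_{i\le pm/q}H_l(a_i),\qquad F=\text{the Euclidean projection of $T/q$ on }\Kk_l .
\]
Reshape $F$ as an $n\times n^{l-1}$ matrix and compute a singular value decomposition. For each left singular vector $u$ with singular value at least $\gamma/2$, form $u'$ by keeping its $64q^4s_t$ largest entries in modulus. The children are $x$ and all the vectors $x\pm(\gamma\rho/4)u'$. Their number is bounded by a constant, since $\norm F_2\le1$.

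We claim that if $x_0-x$ is $s_t$-sparse, $\norm{x_0-x}_2\le\rho$ and $\rho\ge2q\delta$, then some child is within distance $\lambda\rho$ of $x_0$. Note that $x_0-x'$ is $s_{t+1}$-sparse for every child $x'$.

Put $d=\norm{x_0-x}_2$. If $d\le\rho/2$, the child $x$ works. Otherwise let $v=(x_0-x)/d$, $z=\Phi v$ and $r=(y-\Phi x)/d=z+w/d$. Conditions (a) and (b) of Lemma~\ref{lem-detect} follow from~\eqref{R1} and~\eqref{R2}, and (c) holds because $\delta/d\le1/q$. So for some $(l,p)$ and some $V=\pm v^{\otimes l}\in\Kk_l$ we have $\dotp TV\ge1/q$. On the other hand, \eqref{R2} and~\eqref{eq-hermite} give $\dotp TF\le\norm F_2+\eps$, whatever the order of the rows. The projection satisfies $\dotp{T/q-F}{V-F}\le0$, whence
\[
\dotp FV\ge\frac{\dotp TV-\dotp TF}{q}+\norm F_2^2
\ge\frac1{q^2}-\frac\eps q+\Big(\norm F_2^2-\frac{\norm F_2}q\Big)
\ge\frac1{q^2}-\frac1{4q^2}-\frac1{4q^2}=\gamma .
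\]
Thus $\sum_i\sigma_i^2\dotp{u_i}v^2=\norm{F^*v}_2^2\ge\gamma^2$, where $\sigma_i$ and $u_i$ are the singular values and left singular vectors of $F$. The terms with $\sigma_i<\gamma/2$ contribute at most $\gamma^2/4$, and $\sum_i\sigma_i^2\le1$. One of the selected vectors therefore satisfies
\begin{equation}\label{eq-corr}
|\dotp uv|\ge\sqrt3\,\gamma/2>3\gamma/4 .
\end{equation}
Since $64q^4=16/\gamma^2$, we have $\norm{u-u'}_\infty\le\gamma/(4\sqrt{s_t})$. As $\norm v_1\le\sqrt{s_t}$, it follows that $|\dotp{u'}v|\ge\gamma/2$. With the appropriate sign, the squared distance from the child to $x_0$ is at most
\[
d^2-\frac{\gamma^2\rho d}4+\frac{\gamma^2\rho^2}{16}\le\rho^2\Big(1-\frac{\gamma^2}{16}\Big),
\]
which proves the claim.

\emph{Step 2: halving the radius with a short list.}
Suppose that we have at most $4/\zeta$ vectors, all $k$-sparse, one of which is within $\rho$ of $x_0$, and that $\theta\rho\ge2q\delta$. Form their descendants over $L$ generations, with radii $\rho,\lambda\rho,\dots,\lambda^{L-1}\rho$. Then keep the $k$ largest entries of each descendant. This truncation at most doubles the distance to $x_0$, so one resulting vector $x^\star$ is within $2\theta\rho$ of $x_0$.

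For each resulting vector $x$, let
\[
S(x)=\{i:|y_i-\dotp{a_i}x|\le(2B+1)\theta\rho\}.
\]
Discard $x$ if $|S(x)|<\zeta m/2$. The vector $x^\star$ survives. Indeed, by~\eqref{R1}, $|\dotp{a_i}{x_0-x^\star}|\le2B\theta\rho$ for all but $\zeta m/2$ indices, while $|w_i|\le\delta\le\theta\rho$ for at least $\zeta m$ indices.

The new list is a maximal subset of the survivors with pairwise distances larger than $\rho/4$. It contains a vector within $\rho/4+2\theta\rho\le\rho/2$ of $x_0$. For distinct members $x,x'$, condition~\eqref{R1} and the bound $\PP(|Z|\le t)\le t$ give
\[
\frac1m|S(x)\cap S(x')|\le8(2B+1)\theta+\eps\le\frac{\zeta^2}{16}.
\]
If there were $\lceil4/\zeta\rceil\le5/\zeta$ members, Bonferroni's inequality would give at least $(2-25/32)m>m$ indices in the union of their sets. So the new list has at most $4/\zeta$ members.

\emph{Step 3: initialization and output.}
At least $\zeta m$ indices satisfy $|\dotp{a_i}{x_0}|\le\norm y_\infty+\delta$. By~\eqref{R1}, $\norm{x_0}_2\le\rho_0=2(\norm y_\infty+\delta)/\zeta$. Start from the list $\{0\}$ and the radius $\rho_0$, and repeat Step~2 until $\rho<2q\delta/\theta$. The final list has the required size and accuracy.

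Suppose now that $\eta<1/2$, and put $\kappa=1/2-\eta$. Let $\mathrm{med}(x)$ be the $\lceil m/2\rceil$-th smallest entry of $|y-\Phi x|$, and choose $B'$ with $\PP(|Z|>B')\le\kappa/2$. For every $k$-sparse $x$, condition~\eqref{R1} gives
\begin{equation}\label{eq-median}
\frac\kappa2\norm{x-x_0}_2-\delta\le\mathrm{med}(x)\le B'\norm{x-x_0}_2+\delta .
\end{equation}
For the left inequality, at least $\kappa m$ indices satisfy $|\dotp{a_i}{x-x_0}|\le\mathrm{med}(x)+\delta$. For the right one, at most $(\kappa+\eta)m=m/2$ residuals exceed the stated bound. The member of the list with the smallest median is therefore within $C\delta$ of $x_0$. The statement on the support follows from $\norm{\hat x-x_0}_\infty\le C\delta$.

There are $O(\log(2+\norm y_\infty/\delta))$ rounds. Each uses a bounded number of sorts, semidefinite programs and singular value decompositions of polynomial size. These need only be solved to fixed accuracy: the bound $3\gamma/4$ in~\eqref{eq-corr} persists if $F$ is replaced by any tensor within distance $\gamma/20$. The number of arithmetic operations is thus polynomial. \qed

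\begin{rem}
Inequality~\eqref{eq-median} only uses~\eqref{R1}. Minimizing the median residual over all $k$-sparse vectors therefore succeeds for every $\eta<1/2$ with $m\ge Cm_1$. In that range, the steps in Table~\ref{tab} are purely computational.
\end{rem}

\paragraph{Proof of Theorem~\ref{thm-main}(ii)}
Since $j\,60^{1/j}\ge e\log60>11$, condition~\eqref{eq-hard} implies $k\ge\sqrt N\ge22D$.

\emph{Step 1: overlaps.}
Let $v,v'$ be independent with law $\Pi$, let $\omega=\dotp v{v'}$, and let $S$ be the size of the intersection of their supports. The $i$-th factorial moment of $S$ is at most $(k^2/n)^i$. Its moments are therefore at most those of a Poisson variable of mean $k^2/n$, and $\norm S_{L^p}\le k^2/n+p$ for integers $p\ge1$. Write $v$ and $v'$ as normalized Gaussian vectors. By independence of norm and direction,
\[
\EE\omega^{2p}\le k^{-2p}(2p-1)!!\;\EE[S(S+2)\cdots(S+2p-2)]\le\Big(\frac{p\,(k^2/n+3p)}{k^2}\Big)^p\le\Big(\frac{4p^2}N\Big)^p .
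\]
Odd moments vanish, and we have shown that
\begin{equation}\label{eq-overlap}
\norm\omega_{L^d}\le d/\sqrt N\qquad\text{for even }d.
\end{equation}
Moreover, $|\omega|$ is stochastically dominated by $|u_1|$, where $u$ is uniform on the sphere of $\RR^k$. Since
\[
\EE(1-u_1^2)^{-2D}=\prod_{i=1}^{2D}\frac{k-2i}{k-1-2i}\le2^{2D},
\]
we obtain
\begin{equation}\label{eq-inverse}
\norm{(1-|\omega|)^{-1}}_{L^{2D}}\le4 .
\end{equation}

\emph{Step 2: polynomials.}
Let $c_l(y)=\EE[h_l(Z)\mid Y=y]$ and $\mu_l=\EE c_l(Y)^2$. Then $\mu_0=1$, $\mu_l=0$ for $1\le l<j$, and $\mu_l\le1$ by Jensen's inequality. Under $P_v$ we have $\EE[H_l(a)\mid y]=c_l(y)v^{\otimes l}$. Expand
\[
f=\sum_{|\mathbf l|\le D}\Big\langle f_{\mathbf l}(y),\bigotimes_{i=1}^mH_{l_i}(a_i)\Big\rangle,\qquad|\mathbf l|=l_1+\dots+l_m,
\]
with coefficients symmetric in each block. The term $\mathbf l=0$ has the same expectation under both laws, and $\sum_{\mathbf l\ne0}\EE\norm{f_{\mathbf l}(y)}_2^2\le\Var_0f$. Also $\norm{\EE v^{\otimes d}}_2^2=\EE\omega^d$. The Cauchy--Schwarz inequality gives
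\begin{equation}\label{eq-cs}
(\EE_1f-\EE_0f)^2\le\Var_0f\sum_{1\le|\mathbf l|\le D}\EE\omega^{|\mathbf l|}\prod_{i=1}^m\mu_{l_i}.
\end{equation}
Put $t=D/\sqrt N\le1/2$. By~\eqref{eq-overlap}, the sum is at most $(1+2t^j)^m-1$. By~\eqref{eq-hard}, $2mt^j\le(2j)^{-j}/30\le1/480$. Since $e^{1/480}-1<1/400$, the second assertion follows.

\emph{Step 3: queries.}
Let $\mathcal B$ be a set with $\Pi(\mathcal B)\ge e^{-D}$, and let $P_{\mathcal B}$ be the average of $P_v$ under $\Pi(\cdot\mid\mathcal B)$. Repeat the calculation~\eqref{eq-cs} with one sample, this prior, and no bound on the degree. It gives
\begin{equation}\label{eq-chi}
\Big(\int f\,dP_{\mathcal B}-\EE_0f\Big)^2\le\chi\Var_0f,\qquad\chi=\EE\Big[\frac{|\omega|^j}{1-|\omega|}\Bigm|v,v'\in\mathcal B\Big],
\end{equation}
for $f$ polynomial in $a$. By H\"older's inequality, \eqref{eq-overlap}, \eqref{eq-inverse} and~\eqref{eq-hard},
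\[
\chi\le\Pi(\mathcal B)^{-2/D}\,\norm\omega_{L^{2jD}}^j\,\norm{(1-|\omega|)^{-1}}_{L^{2D}}\le4e^2\Big(\frac{2jD}{\sqrt N}\Big)^j<\frac1{2m}.
\]
On these functions, integration against $P_{\mathcal B}$ is thus represented by some $g\in L^2(P_0)$. The measures $P_{\mathcal B}$ and $gP_0$ have all exponential moments in $a$, and they agree on products of a polynomial in $a$ and a bounded function of $y$. They are therefore equal, and~\eqref{eq-chi} extends to every bounded measurable $f$.

Let the oracle answer $p_0=\EE_0f$ whenever this is allowed, and the exact value $p$ otherwise. If $p_0$ is not allowed, then
\[
\Var_0f\le p_0(1-p_0)\le p(1-p)+|p-p_0|<2m(p-p_0)^2 .
\]
For either sign of $p-p_0$, the set of signals for which this happens has measure less than $e^{-D}$. Otherwise it would contradict~\eqref{eq-chi}.

Fix the random seed of the algorithm and consider its run with all answers equal to $p_0$. The actual run coincides with it outside a set of signals of measure $2Qe^{-D}$. Its outputs do not depend on $x_0$. Two unit vectors within $1/2$ of the same output have overlap at least $1/2$. By~\eqref{eq-overlap}, each output is thus within $1/2$ of $x_0$ with probability at most $\PP(\omega\ge1/2)^{1/2}\le(4D/\sqrt N)^D\le e^{-D}$. \qed

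\begin{rem}
The polynomial bound concerns testing, which is no harder than decoding when $m\gg m_1$. Under $P_0$, the VC bound used for~\eqref{R1} shows that no $k$-sparse vector of norm at least $1/2$ fits a fixed fraction of the observations within a small enough tolerance. Checking the output of a decoder therefore distinguishes the two laws.
\end{rem}

\section{Numerical values of the thresholds}\label{sec-values}

This section proves Proposition~\ref{prop-values}. The numerical values are evaluations of closed formulas.

\paragraph{The first threshold}
Let $b=\sqrt{2\log2}$, so that $\varphi(b)=\varphi(0)/2$. Then $|Z|\mathbf 1_{|Z|<b}$ and $|Z|\mathbf 1_{|Z|>b}$ have the same mean. The certificate $\mathcal D=\{\pm z/(2b)\}$ gives $\EE u_{\mathcal D}(Z)=\PP(|Z|<b)$, so $\eta_1\ge\PP(|Z|>b)$ by~\eqref{eq-dual}.

Conversely, for $0<r<b$ define $t(r)>b$ by $\varphi(t)=\varphi(0)-\varphi(r)$. Set $Y=Z$ if $|Z|<b$, and $Y=-\sign(Z)r$ if $|Z|=t(r)$. Given $Y=r$, the variable $Z$ takes the values $r$ and $-t$ with weights proportional to $\varphi(r)$ and $\varphi(t)|t'|$. Differentiating the definition of $t$ gives $r\varphi(r)=t\varphi(t)|t'|$. By symmetry, the pair is $1$-blind.

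\paragraph{The second threshold}
Take $\mathcal D=\{\frac{16}{17}(z^2-1),\pm\frac8{17}z\}$, and put $c=(\sqrt{17}-1)/4$ and $b=17/16$. The identity $1+\frac{16}{17}(z^2-1)-\frac8{17}|z|=\frac1{17}(4|z|-1)^2$ gives
\[
u_{\mathcal D}(z)=\begin{cases}
1+\frac{16}{17}(z^2-1),&|z|\le c,\\
1-\frac8{17}|z|,&c\le|z|\le b,\\
\frac8{17}|z|,&b\le|z|\le1/c,\\
\frac{16}{17}(z^2-1),&|z|\ge1/c .
\end{cases}
\]
Integrating, and using $1/c-c=1/2$, we get
\[
\eta_2\ge\PP(|Z|>b)+\frac{32}{17}\Big(\frac{\varphi(c)}c-\varphi(b)-c\,\varphi(1/c)\Big).
\]
To five decimals, $\PP(|Z|>b)=0.28801$, $\varphi(c)=0.29413$, $\varphi(b)=0.22687$ and $\varphi(1/c)=0.17567$. The right-hand side is approximately $0.3119$.

For the upper bound, let $\psi(z)=z\varphi(z)$. For $0<r<1$ define $t(r)>1$ by $\psi(t)=\psi(r)$, so that
\begin{equation}\label{eq-balance}
(t^2-1)\varphi(t)|t'|=(1-r^2)\varphi(r).
\end{equation}
The inequality $x\le\sinh x$ at $x=\log r^{-2}$ says that $\psi(1/r)\le\psi(r)$. Hence $t\le1/r$, and $\vartheta=(t-1/t)/(1/r-r)$ lies in $[0,1]$. Set $Y=Z$ if $|Z|<1$. If $|Z|=t(r)$, set $Y=\xi\sign(Z)r$, where $\xi$ is a random sign of conditional mean $-\vartheta$. Given $Y=r$, the value $r$ has weight $\varphi(r)$ and the values $\pm t$ have weights $\varphi(t)|t'|(1\mp\vartheta)/2$. By~\eqref{eq-balance}, both $Z^2-1$ and $Z$ have conditional mean zero. Therefore $\eta_2\le\PP(|Z|>1)<0.318$.

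\paragraph{A lower bound for all thresholds}
Let $p=\lfloor j/4\rfloor$ and $\mathsf K(y,z)=\sum_{l\le2p}h_l(y)h_l(z)$. For a $j$-blind pair,
\[
\PP(Y=Z)\le\EE\frac{\mathsf K(Y,Z)^2}{\mathsf K(Y,Y)^2}=\EE\frac1{\mathsf K(Y,Y)} .
\]
The relations $h_l'=\sqrt l\,h_{l-1}$ and $yh_l=\sqrt{l+1}\,h_{l+1}+\sqrt l\,h_{l-1}$ give
\[
\frac{d}{dy}\mathsf K(y,y)=2y\sum_{l<2p,\ l\text{ odd}}h_l(y)^2 .
\]
So $\mathsf K(y,y)$ is minimal at $0$, where it equals $\sum_{i\le p}\binom{2i}i4^{-i}=(2p+1)\binom{2p}p4^{-p}$. Consequently
\[
1-\eta_j\le\frac{4^p}{(2p+1)\binom{2p}p}\sim\sqrt{\frac\pi j}.
\]
For $j=12$ the bound is $16/35<1/2$.

\paragraph{A matching adversary for large $j$}
Fix $\eps>0$, and let $t=\sqrt{2j(1+\eps)}$ and $s=2\pi/t$. Let $Y_0\in[-s/2,s/2)$ be the reduction of $Z$ modulo $s$. We correct the pair $(Z,Y_0)$ so that it becomes exactly $j$-blind.

Let $f_l$ be the Hermite functions, orthonormal in $L^2(dz)$. They satisfy $|f_l|\le1$ and $\hat f_l=\sqrt{2\pi}(-\mathrm i)^lf_l$, where $\hat f(x)=\int f(z)e^{-\mathrm ixz}dz$. If $p$ is a polynomial of degree at most $j$, then $p\varphi$ lies in the span of $f_0,\dots,f_j$. Poisson summation therefore gives
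\begin{equation}\label{eq-poisson}
s\sum_{\nu\in\mathbb Z}(p\varphi)(y+\nu s)=\EE[p(Z)(1+g(y,Z))],
\end{equation}
where
\[
g(y,z)=\sqrt{2\pi}\sum_{\nu\ne0}e^{\mathrm i\nu ty}\sum_{l\le j}(-\mathrm i)^lf_l(\nu t)f_l(z).
\]
This function is real, and its mean in $y$ over a period is zero. For $u>0$, Mehler's formula gives
\[
\sum_{l\le j}f_l(x)^2\le e^{2uj}\sum_{l\ge0}e^{-2ul}f_l(x)^2=\frac{\exp(2uj-x^2\tanh u)}{\sqrt{\pi(1-e^{-4u})}} .
\]
Choose $u$ with $\tanh u>u/(1+\eps)$. For $|x|\ge t$ the right-hand side is at most $C_\eps e^{-c_\eps x^2}$. Hence $\kappa_j=\sup|g|\to0$ as $j\to\infty$.

Define the law of $(Z,Y)$ on $\RR\times[-s/2,s/2)$ as
\[
\frac1{1+\kappa_j}\Big(\mathrm{Law}(Z,Y_0)+(\kappa_j-g(y,z))\,\varphi(z)\,dz\,\frac{dy}s\Big).
\]
This is a non-negative measure whose first marginal is standard Gaussian. By~\eqref{eq-poisson}, $Y$ is uniform and $\EE[p(Z)\mid Y]=\EE p(Z)$ whenever $\deg p\le j$. The pair is thus $j$-blind, and
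\[
1-\eta_j\ge\frac{\PP(|Z|<s/2)}{1+\kappa_j}\sim\sqrt{\frac\pi{j(1+\eps)}} .
\]
Letting $\eps\to0$ completes the proof of Proposition~\ref{prop-values}. \qed

\section{Conclusion}

For Gaussian measurements with adversarial outliers, the scalar problem~\eqref{eq-eta} determines how many measurements our polynomial-time decoder needs, and the resulting exponents are optimal for statistical queries and low-degree tests. The breakdown point of the $\ell_1$ loss is the first of these thresholds. Passing it requires moments of order two and about $\min(k^2,n)$ measurements. It remains open to base the lower bounds on a standard hardness assumption, and to determine whether every exponent occurs.

\small
\normalsize

\appendix
\section{Proof of Lemma~\ref{lem-reg} for odd orders}\label{app}

Let $l=2p+1\ge3$ and $m\ge n^{l/2}$. We construct $\Kk_l$ and prove~\eqref{eq-dense}. View a tensor $U$ as an $n^{2p}\times n$ matrix, with rows indexed by pairs $(\mathbf b,\mathbf c)$ of elements of $\{1,\dots,n\}^p$. For a square matrix $\Gamma$ indexed by such pairs, let
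\[
\widetilde\Gamma_{(\mathbf b,\mathbf b'),(\mathbf c,\mathbf c')}=\Gamma_{(\mathbf b,\mathbf c),(\mathbf b',\mathbf c')} .
\]
Define $\Kk_l$ as the set of $U$ for which there are $\Gamma,\Sigma$ with
\[
\begin{pmatrix}\Gamma&U\\U^*&\Sigma\end{pmatrix}\succeq0,\qquad\tr\Gamma\le1,\qquad\tr\Sigma\le1,\qquad\norm{\widetilde\Gamma}_*\le1 .
\]
This set is compact, convex and symmetric. It contains $v^{\otimes l}$ for every unit $v$, with $\Gamma=v^{\otimes2p}(v^{\otimes2p})^*$ and $\Sigma=vv^*$. Writing the block matrix as a Gram matrix and using the Cauchy--Schwarz inequality gives
\[
\norm U_2^2\le\tr\Gamma\,\tr\Sigma\le1\qquad\text{and}\qquad\dotp GU^2\le\tr(G^*\Gamma G).
\]
Let $M_t(a)$ be the symmetric $n^p\times n^p$ matrix obtained by fixing the last index of $H_l(a)$ to $t$. Expand $\tr(G^*\Gamma G)$ as a double sum over the rows of $\Phi$, and separate the diagonal terms. This yields
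\begin{equation}\label{eq-split}
R^2\le\frac1{m^2}\big\|[H_l(a_1),\dots,H_l(a_m)]\big\|_\op^2+\norm W_\op,
\end{equation}
where
\[
W=\frac1{m^2}\sum_{i\ne i'}\xi_i\xi_{i'}\sum_{t=1}^nM_t(a_i)\otimes M_t(a_{i'}).
\]
The first matrix in~\eqref{eq-split} is a sum of $m$ independent centered blocks. By~\eqref{eq-matrix} and~\eqref{eq-var}, the expectation of the first term is $\lessapprox(mn+n^{2p}+n^l)/m^2\lessapprox n^{l/2}/m$.

To bound $W$, let $A$ be a uniformly random subset of $\{1,\dots,m\}$. Then $W=4\EE_AW_A$, where
\[
W_A=\frac1m\sum_{i\in A}\xi_iX(a_i),\qquad X(a)=\sum_tM_t(a)\otimes G'_t,\qquad G'_t=\frac1m\sum_{i\notin A}\xi_iM_t(a_i).
\]
Fix $A$ and put $\sigma^2=\norm{\sum_t(G'_t)^2}_\op$. This is the squared operator norm of an $n^p\times n^{p+1}$ reshaping of a partial sum of $G$. By~\eqref{eq-flat}, $\EE\sigma^2\lessapprox n^{p+1}/m$.

Now condition on the matrices $G'_t$. For a unit vector $x\in\RR^{n^p}\otimes\RR^{n^p}$, apply~\eqref{eq-hermite} to each coordinate of $X(a)x$ and sum. This gives
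\[
\EE\norm{X(a)x}_2^2\le n^p\sum_t\norm{(\mathrm{Id}\otimes G'_t)x}_2^2\le n^p\sigma^2,
\]
so $\norm{\EE X(a)^2}_\op\le n^p\sigma^2$. Viewing $X(a)$ as an $n^p\times n^p$ array of blocks, we also have
\[
\norm{X(a)}_\op\le n^p\max_{\mathbf b,\mathbf c}\Big\|\sum_tH_l(a)_{\mathbf b,\mathbf c,t}\,G'_t\Big\|_\op .
\]
Except for the at most $2p$ values of $t$ occurring in $(\mathbf b,\mathbf c)$, we have $H_l(a)_{\mathbf b,\mathbf c,t}=l^{-1/2}H_{l-1}(a)_{\mathbf b,\mathbf c}\,a(t)$. Moreover $\norm{G'_t}_\op\le\sigma$, and $\EE\norm{\sum_ta(t)G'_t}_\op^2\lessapprox\sigma^2$ by~\eqref{eq-matrix}. Hypercontractivity and H\"older's inequality therefore give $\EE\max_{i\in A}\norm{X(a_i)}_\op^2\lessapprox n^{2p}\sigma^2$.

A last application of~\eqref{eq-matrix} yields
\[
\EE\norm{W_A}_\op^2\lessapprox\Big(\frac{n^p}m+\frac{n^{2p}}{m^2}\Big)\EE\sigma^2\lessapprox\frac{n^l}{m^2}.
\]
Hence $\EE\norm W_\op\lessapprox n^{l/2}/m$, and~\eqref{eq-split} gives $\EE R^2\lessapprox n^{l/2}/m$. Hypercontractivity turns this into~\eqref{eq-dense}. \qed

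\end{document}
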